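\documentclass[onecolumn,showpacs,showkeys,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb{E}}
\def\Dir{\mathcal{D}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\endpf{\hfill$\square$\medskip}

\begin{document}

\title{Two-step relaxation of the specific heat in the FPU system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give analytical results on the time-dependent specific heat of a Fermi--Pasta--Ulam $\beta$-chain in contact with a heat bath, for Gibbs-distributed initial data. Carati and Galgani found numerically that at low temperature $T$ this quantity levels off below its canonical value, and they expected it to reach that value on a much longer time scale. We prove both facts, in the thermodynamic limit, for a Langevin bath acting on the wave numbers $|k|\le\kappa$. The specific heat stays close to $\kappa/\pi$ for $1\ll t\ll T^{-2}$, and approaches the canonical value on the scale $T^{-2}$. For $\kappa\ge\pi/2$ we determine the whole relaxation curve, uniformly in time. For a bath with a Landau--Teller profile, which has no cutoff, we prove a logarithmic aging law.
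\end{abstract}

\pacs{05.45.-a, 05.20.-y, 05.70.Ln}
\keywords{FPU, specific heat, metastability, kinetic time}
\maketitle

The experiment of Fermi, Pasta and Ulam \cite{FPU} raised the question of how long a weakly anharmonic chain takes to thermalize. When only a few long waves are excited, simulations show two stages: a packet of modes forms rather soon, and equipartition comes much later \cite{BGG}. Such initial data, however, have negligible Gibbs measure.

For Gibbs-distributed data in the thermodynamic limit, the rigorous results are lower bounds on relaxation times (see the survey \cite{survey}). The energies of packets of modes \cite{MBC} and the Toda integrals \cite{GMMP} are adiabatic invariants for times almost of order $1/T$. In a diatomic chain with a large mass ratio, the optical energy is frozen for longer \cite{Mai}. For the $\beta$-model, kinetic theory predicts relaxation on the scale $T^{-2}$ \cite{LS}, but the kinetic equation has been derived, for random-phase data, only up to the power $2/3$ of that time \cite{VW}. All these theorems concern an isolated chain, and they stop before any relaxation of order one has taken place.

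To detect metastability for typical data, Carati and Galgani \cite{CG} put the chain in contact with a bath and followed its energy $H$ through the function
\begin{equation}\label{F}
F(t)=\frac{\E\,(H(t)-H(0))^2}{2NT^2}\ ,
\end{equation}
the average being over the stationary Gibbs process. This is the specific heat seen in a measurement of duration $t$. They simulated $100$ particles hit at one end by a gas. At their lowest temperature $F$ levelled off near $0.75$, although the canonical value $C_V$ is close to $1$. The second rise that they expected was out of numerical reach. Aging effects had been observed earlier in \cite{CG99}, and a heuristic argument for a plateau in the diatomic chain is given in \cite{Mai}. To our knowledge, neither the plateau nor the escape from it has been proved for an FPU chain.

In the present paper we prove both, and we bound the lifetime of the plateau from above and from below by the same power $T^{-2}$. Our setting differs from that of \cite{CG} in two respects. The chain is a ring. Moreover, the collisions at one end, whose effect on $F$ at a fixed time disappears as $N\to\infty$, are replaced by a Langevin bath acting along the whole chain. We keep the feature of a slow gas that matters here, namely that it exchanges energy with low frequencies only.

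The Hamiltonian is $\sum_x(p_x^2/2m+\Omega^2r_x^2/2+\beta r_x^4/4)$, with $x\in\mathbb Z_N$ and $r_x=q_{x+1}-q_x$. The $r_x$ are treated as independent variables, so that the conserved length of the ring is random, like the other data. Measuring $p,r,t,H$ in the units $\sqrt{mT}$, $\sqrt T/\Omega$, $\sqrt m/\Omega$, $T$, one has
\[
H=\sum_x\Big(\frac{p_x^2}2+\frac{r_x^2}2+\lambda\frac{r_x^4}4\Big)\ ,\qquad \lambda=\frac{\beta T}{\Omega^4}\in(0,1]\ .
\]
The factor $T^2$ then drops out of (\ref{F}). The Gibbs measure $\mu_\lambda\propto e^{-H}$ is a product measure, and $C_V={\rm Var}\,H/N=1+O(\lambda)$.

Let $\hat r_k=N^{-1/2}\sum_xe^{-ikx}r_x$ for $k\in(2\pi/N)\mathbb Z$ modulo $2\pi$, and let $\omega(k)=2|\sin(k/2)|$. An even function of $k$ will also denote the corresponding Fourier multiplier, and a dot will denote the scalar product in $\mathbb R^N$. We replace $p$ by the real field $v$ with $\hat v_k=(e^{ik}-1)\hat p_k/\omega(k)$ and $\hat v_0=\hat p_0$. This is an orthogonal change of variables, so $H$ and $\mu_\lambda$ keep their form. The bath adds a friction $\gamma$ and the matching noise:
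\begin{equation}\label{sde}
dr=\omega v\,dt\ ,\qquad dv=-\omega(r+\lambda r^3)\,dt-\gamma v\,dt+\sqrt{2\gamma}\,dB\ ,\qquad \gamma(k)=\eta(k)\,\omega(k)\ .
\end{equation}
Here $B$ is a standard Brownian motion in $\mathbb R^N$, and $\eta\ge0$ is even and bounded. The process exists for all times and leaves $\mu_\lambda$ invariant.

We speak of a \emph{band bath} if, for some $\kappa\in(0,\pi)$, the function $\eta$ is continuous and positive on $D=[-\kappa,\kappa]$ and vanishes on the complementary arc $U$. The letters $D$ and $U$ also denote the allowed wave numbers in these arcs. We put $\theta=\kappa/\pi$. Constants $C,c>0$ may depend on the bath, but never on $N$, $\lambda$ or $t$. The symbol $o(1)$ refers to the limit $\lambda\to0$, $N\to\infty$, \emph{with no relation imposed between the two}.

The first two results show that the plateau exists and that it ends on the scale $\lambda^{-2}$.

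\begin{theorem}\label{t1}
For a band bath, and for all $N$, $\lambda$ and $t>0$,
\[
|F(t)-\theta|\le C\Big(\frac1N+\frac1t+\lambda^2t\Big)\ .
\]
\end{theorem}

\begin{theorem}\label{t2}
For a band bath one has, uniformly in $t>0$,
\[
\frac1t\int_0^t\big(C_V-F(s)\big)^2ds\le\frac{C}{\lambda^2t}+o(1)\ .
\]
Moreover, every sequence with $\lambda\to0$, $N\to\infty$ has a subsequence along which $F(\tau/\lambda^2)$ converges, locally uniformly in $\tau>0$. Every limit curve tends to $\theta$ as $\tau\to0$ and to $1$ as $\tau\to\infty$.
\end{theorem}

When the bath reaches at least half of the modes, the curve can be computed. The first step is that of the harmonic chain,
\begin{equation}\label{F0}
F_0(t)=\frac1N\sum_{k\in D}\Big(1-\tfrac12{\rm tr}\big(e^{tM_k^{\top}}e^{tM_k}\big)\Big)\ ,\qquad
M_k=\begin{pmatrix}0&\omega(k)\\-\omega(k)&-\gamma(k)\end{pmatrix}.
\end{equation}
To describe the second step, introduce the line shape of mode $k$. This is the probability measure
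\[
\rho_k=\tfrac12\big(\delta_{\omega(k)}+\delta_{-\omega(k)}\big)\quad(k\in U)\ ,\qquad
\rho_k(d\nu)=\frac1\pi\,\frac{\gamma\,\omega^2\,d\nu}{(\nu^2-\omega^2)^2+\gamma^2\nu^2}\quad(k\in D,\ k\ne0)\ .
\]
For even functions on $U$, extended by zero to $D$, let $(f,f')=\int_Uff'\,dk/2\pi$. Define a symmetric operator $\Lambda$ by
\begin{equation}\label{Lam}
(f,\Lambda f)=\frac{3\pi}2\int'\frac{dk_1dk_2dk_3}{(2\pi)^3}\int\prod_{j=1}^4\rho_{k_j}(d\nu_j)\ \delta\Big(\sum_j\nu_j\Big)\Big(\sum_jf(k_j)\nu_j\Big)^2 .
\end{equation}
Here $k_4=-k_1-k_2-k_3$, and the prime means that at least one $k_j$ lies in $D$. This is the linearized four-phonon collision operator (compare \cite{LS}), with the lines of the damped modes broadened by the bath. Our main result is the following.

\begin{theorem}\label{t3}
For a band bath with $\kappa\ge\pi/2$, the operator $\Lambda$ is bounded, $\Lambda\ge c>0$, and
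\[
\sup_{t\ge0}\Big|F(t)-F_0(t)-\big(1,(1-e^{-\lambda^2t\Lambda})1\big)\Big|=o(1)\ .
\]
In particular, for $\tau>0$, $F(\tau/\lambda^2)$ converges to $1-(1,e^{-\tau\Lambda}1)$. This function increases from $\theta$ to $1$ and approaches $1$ exponentially fast.
\end{theorem}

Kinetic limits for wave equations with noise and damping were studied in \cite{DK,GH}, with a damping that vanishes together with the nonlinearity. Here it is of order one on some modes and absent on the others.

The freezing does not require a sharp cutoff. According to Landau and Teller \cite{LT}, a gas at temperature $T$ couples to an oscillator of frequency $\omega$ through a factor $\exp[-{\rm const}\,(\omega^2/T)^{1/3}]$. With this profile every nonzero mode is damped, and the plateau becomes a logarithmic drift.

\begin{theorem}\label{t4}
Let $\eta=\exp[-(\omega^2/\lambda)^{1/3}]$, $N\ge1/\lambda$ and $\ell=\log(1/\lambda)$. For small $\lambda$ and all $t$, one has $F(t)\le C(\lambda^{1/2}\ell^{3/2}+\lambda^2\ell^3t)$. If $t=\lambda^{-a}$ with $a\in(\frac12,\frac32)$ fixed, then
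\[
F(t)=(1+o(1))\,\frac{\sqrt\lambda}{\pi}\,\big[\log(\sqrt\lambda\,t)\big]^{3/2}\ .
\]
\end{theorem}

We now come to the proofs. They use variance estimates of the kind introduced in \cite{MBC}, and the forward--backward martingale bound \cite{KLO}, which was applied to anharmonic chains in \cite{BH}. Theorem~\ref{t2} borrows the idea of hypocoercivity \cite{Vil}, and Theorem~\ref{t3} follows the perturbed test function method \cite{Kur}.

The generator of (\ref{sde}) is $L=A+S=L_0+\lambda L_1$, where
\[
A=A_0+\lambda L_1\ ,\quad A_0=(\omega v)\cdot\partial_r-(\omega r)\cdot\partial_v\ ,\quad L_1=-(\omega r^3)\cdot\partial_v\ ,\quad S=\partial_v\cdot\gamma\partial_v-(\gamma v)\cdot\partial_v\ .
\]
In $L^2(\mu_\lambda)$ the operator $A$ is antisymmetric and $S$ is symmetric. Hence $L^*=-A+S=\Theta L\Theta$, where $\Theta$ reverses the sign of $v$. Observables are considered modulo constants, with the scalar product $\langle G,G'\rangle={\rm Cov}_{\mu_\lambda}(G,G')/N$ and the norm $\|\cdot\|$. A subscript $0$ refers to the Gaussian measure $\mu_0$. The semigroup $e^{tL}$ is a contraction.

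For an even function $f$, define the packet energy $E_f$ and its current $j_f$ by
\[
E_f=\tfrac12(r\cdot fr+v\cdot fv)\ ,\qquad j_f=(f\omega v)\cdot r^3\ .
\]
Then $AE_f=-\lambda j_f$ and $\langle E_\phi,E_f\rangle_0=N^{-1}\sum_k\phi f$.

We call a polynomial \emph{admissible} if it is a sum of a bounded number of terms
\[
N^{1-n/2}\sum_{k_1+\dots+k_n=0}K(k_1,\dots,k_n)\,\hat z^1_{k_1}\cdots\hat z^n_{k_n}\ ,\qquad z^i\in\{r,v\}\ ,\quad n\in\{2,4,6,8\}\ ,
\]
with $K$ real and even under the simultaneous change of sign of all $k_j$. Its size $[G]$ is the largest value of $|K|$. The operator $L_1$ raises the degree by two and multiplies the size by at most $C$.

\begin{lemma}\label{l1}
For admissible $G,G'$ one has $|\langle G,G'\rangle|\le C[G][G']$ and $|\langle G,G'\rangle-\langle G,G'\rangle_0|\le C\lambda[G][G']$.
\end{lemma}

\noindent\emph{Proof.} The joint cumulant of $m$ Fourier coefficients of $r$ vanishes unless their wave numbers add up to zero. In that case it equals $N^{1-m/2}$ times the $m$-th one-site cumulant. The same holds for $v$, and mixed cumulants vanish.

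The covariance of two terms of degrees $n,n'$ is a sum over those partitions of the $n+n'$ factors in which some class meets both terms. For a partition with $b$ classes there are $b$ constraints from the classes, and exactly one more from the two terms. So $N^{n+n'-b-1}$ choices of wave numbers remain. The total power of $N$ is
\[
\Big(2-\frac{n+n'}2\Big)+\Big(b-\frac{n+n'}2\Big)+(n+n'-b-1)=1\ .
\]
Both bounds follow, since the one-site cumulants are Lipschitz in $\lambda\in[0,1]$. \endpf

Let $X_s$ be the stationary process, and let $\Dir(u)=\E[\partial_vu\cdot\gamma\partial_vu]=-N\langle u,Su\rangle$.

\begin{lemma}\label{l2}
For polynomials $u,G$ and a deterministic function $a$,
\[
\E\Big(\int_0^ta(s)\,Su(X_s)\,ds\Big)^2\le2\Dir(u)\int_0^ta^2\,ds\ ,\qquad
\int_0^\infty\langle G,e^{sL}Su\rangle^2ds\le2\|G\|^2\,\frac{\Dir(u)}N\ .
\]
\end{lemma}

\noindent\emph{Proof.} It suffices to take $a$ smooth. Apply It\^o's formula to $a(s)u(X_s)$, and again along the reversed process, whose generator is $L^*$. In the sum of the two formulas the boundary terms, the terms with $a'$ and the terms with $A$ cancel. So $-2\int a\,Su\,ds$ is the sum of two stochastic integrals, each of variance $2\Dir(u)\int a^2$. This gives the first bound. Taking the covariance with $G(X_0)$, and then the supremum over $a$, gives the second. \endpf

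The following estimates hold for any $\eta$ and any splitting of the modes into symmetric sets $D$, $U$ with $\eta>0$ on $D$. Their constants depend only on $\sup\eta$. Put
\[
Y=E_{1_D}\ ,\qquad Z=H-Y=E_{1_U}+\frac\lambda4\sum_xr_x^4\ ,\qquad
\eps=\frac1N\sum_{U}\gamma+\frac{\lambda^2}N\sum_{D}\frac\omega\eta\ .
\]

Consider first $Z$. Since $AH=0$, we have
\begin{equation}\label{AZ}
AZ=\lambda j_{1_D}=-\lambda Su_0\ ,\qquad u_0=(\eta^{-1}1_Dv)\cdot r^3\ ,\qquad \Dir(u_0)=\E[r_x^6]\sum_D\frac\omega\eta\ .
\end{equation}
The increment $\Delta Z=Z(X_t)-Z(X_0)$ is the sum of $\int_0^t(SZ-\lambda Su_0)\,ds$ and a martingale of variance $2t\Dir(Z)=2t\sum_U\gamma$. By Lemma~\ref{l2},
\begin{equation}\label{dZ}
\E(\Delta Z)^2/2N=\langle Z,Z-e^{tL}Z\rangle\le C\eps t\ .
\end{equation}

Consider next $Y$. Along the flow of $M_k$ on $\mathbb R^2$, the form $r^2+v^2+\delta\eta rv$ has derivative $-\gamma[(2-\delta)v^2+\delta r^2+\delta\eta rv]$. Taking $\delta$ small, we obtain
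\begin{equation}\label{decay}
|e^{sM_k}|\le Ce^{-c\gamma(k)s}\ .
\end{equation}
The harmonic evolution of $Y$ is $Y_s=e^{sL_0}Y=\frac12\sum_D|e^{sM_k}(\hat r_k,\hat v_k)^{\top}|^2$, so that $\langle Y,Y-Y_t\rangle_0=F_0(t)$. One has
\[
L_1Y_s=\sum_{x,y}r_x^3\,\big[b(x-y)r_y+b'(x-y)v_y\big]\ ,
\]
where the symbols of $b,b'$ are supported in $D$ and bounded by $C\omega e^{-c\gamma s}$. Terms with different sets $\{x,y\}$ are uncorrelated, because the one-site measures are even. Parseval's identity and Duhamel's formula then give
\begin{equation}\label{dY}
\|e^{tL}Y-Y_t\|\le C\lambda\int_0^t\Big(\frac1N\sum_D\omega^2e^{-c\gamma s}\Big)^{1/2}ds\ .
\end{equation}

\noindent\emph{Proof of Theorem~\ref{t1}.} For a band bath $\eps\le C\lambda^2$, and $\gamma\ge c\,\omega$ on $D$. The average over $k$ in (\ref{dY}) is at most $C(1+s)^{-3}$, so $\|e^{tL}Y-Y_t\|\le C\lambda$ for all $t$. Since $Y$ and $Z$ are even under $\Theta$, one has $\langle Y,e^{tL}Z\rangle=\langle Z,e^{tL}Y\rangle$. Therefore
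\[
F(t)=\langle H,H-e^{tL}H\rangle=\langle Y+2Z,\,Y-e^{tL}Y\rangle+\langle Z,Z-e^{tL}Z\rangle\ .
\]
Under $\mu_0$, the packet $E_{1_U}$ is independent of $Y$ and $Y_t$. Lemma~\ref{l1} thus gives, uniformly in $t$ and $N$,
\begin{equation}\label{split}
F(t)=F_0(t)+\zeta(0)-\zeta(t)+O(\lambda)\ ,\qquad \zeta(t)=\langle Z,e^{tL}Z\rangle\ .
\end{equation}
By (\ref{decay}), $|F_0(t)-\theta|\le C(1/N+1/t)$. The theorem follows from (\ref{dZ}) and the inequality $\lambda\le1/t+\lambda^2t$. \endpf

\noindent\emph{Proof of Theorem~\ref{t4}.} Write $\omega=\sqrt\lambda\,y^{3/2}$, so that $\eta=e^{-y}$, and choose $D=\{y\le\ell\}$. The fraction $d$ of modes in $D$ is of order $\lambda^{1/2}\ell^{3/2}$, and $\|Y\|^2\le Cd$. On $D$ one has $\lambda^2/\eta\le\lambda$, so $D$ contributes at most $C\lambda^2\ell^3$ to $\eps$. Comparison with an integral shows that $U$ contributes at most $C\lambda\int_\ell^\infty y^2e^{-y}dy+C\lambda^{3/2}\ell^{3/2}/N$. Hence $\eps\le C\lambda^2\ell^3$.

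By the Schwarz inequality, the right-hand side of (\ref{dY}) is at most $C\sqrt{\eps t}$. Expand $F=\E(\Delta Y+\Delta Z)^2/2N$, and use (\ref{dZ}) and the Schwarz inequality for the cross term. This gives
\[
|F(t)-F_0(t)|\le C\big(\lambda+\sqrt{d\,\eps t}+\eps t\big)\ .
\]
Since $F_0\le d$, the first assertion follows. For $t=\lambda^{-a}$ with $a<3/2$, the right-hand side is $o(\sqrt\lambda)$.

It remains to evaluate $F_0$. Each term in (\ref{F0}) lies in $[0,1]$, and between $1-Ce^{-c\gamma t}$ and $2\gamma t$. Here $\gamma t=y^{3/2}e^{(a-1/2)\ell-y}$. For any $\delta>0$, the terms with $1\le y\le(a-\frac12-\delta)\ell$ therefore tend uniformly to $1$, and those with $y\ge(a-\frac12+\delta)\ell$ tend uniformly to $0$. The modes with $y\le1$ are a fraction $O(\sqrt\lambda)$, and those with $y\le s\ell$ are a fraction $(1+o(1))\sqrt\lambda\,(s\ell)^{3/2}/\pi$. Letting $\delta\to0$ gives the result. \endpf

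From now on the bath is a band bath. To follow the second step we must invert $L_0$, and this is done on Wick polynomials.

Wick ordering with respect to $\mu_0$ changes the size of an admissible polynomial by at most a factor $C$, because each contraction averages the kernel over one wave number. A Wick term of degree $n$ satisfies $\|G\|_0^2\le CN^{1-n}\sum|K|^2$. On Wick monomials, $L_0$ acts on each factor in turn through the matrix $M_k$. For $k\in U$ we use the eigenvectors
\[
a_k^\sigma=\tfrac12(\hat r_k-i\sigma\hat v_k)\ ,\qquad L_0a_k^\sigma=i\sigma\omega(k)a_k^\sigma\ ,\qquad\sigma=\pm1\ .
\]

Fix the wave numbers of a monomial and the signs of its factors in $U$, and let each factor in $D$ be either $\hat r$ or $\hat v$. We call the resulting family of monomials a \emph{block}, and we put
\[
\Delta=\sum_{k_j\in U}\sigma_j\omega(k_j)\ ,\qquad W=\sum_{k_j\in D}\omega(k_j)\ .
\]
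On the coefficients of a block, $L_0$ acts as a matrix $\mathcal M$ with $|\mathcal M-i\Delta|\le CW$ and, by (\ref{decay}), $|e^{s\mathcal M}|\le Ce^{-cWs}$. Use a Neumann series when $|\Delta|\ge2CW$, and the time integral otherwise. This gives
\begin{equation}\label{res}
|\mathcal M^{-1}|\le\frac C{|\Delta|+W}\ .
\end{equation}
The inversion commutes with complex conjugation and with $k\to-k$, so it preserves admissibility.

The \emph{packet part} of an admissible $R$ is the even function $\pi_R$ on $U$ such that $\langle E_\phi,R\rangle_0=N^{-1}\sum_U\phi\,\pi_R$ for all even $\phi$ supported in $U$. The next lemma says that everything else averages out.

\begin{lemma}\label{l3}
If $R$ is admissible of degree at most $6$, then $R=E_{\pi_R}+Lh+e$, where $h,e$ are polynomials with $\|h\|\le C\lambda^{-1/2}[R]$ and $\|e\|=o(1)[R]$.
\end{lemma}

\noindent\emph{Proof.} Let $[R]=1$ and $\delta=\sqrt\lambda$, with $\lambda$ small. The blocks of degree two with wave numbers in $U$ and opposite signs add up to $E_{\pi_R}$. On the blocks with $|\Delta|+W\ge\delta$ we invert $L_0$. By (\ref{res}) they add up to $L_0h$, with $[h]\le C/\delta$.

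Let $e'$ be the sum of the remaining blocks. We claim that in each degree they are a fraction $o(1)$ of all blocks. If such a block has a factor in $D$, that factor has $\omega<\delta$, which happens for a fraction $O(\delta+1/N)$. Otherwise its degree $n$ is $4$ or $6$, all its wave numbers lie in $U$, and $|\Delta|<\delta$. After eliminating $k_n$, the function $\Delta$ is piecewise analytic, and $\partial_{k_1}\partial_{k_2}\Delta=\sigma_n\omega''(k_n)\ne0$. So its zero set has measure zero. The closed sets $\{|\Delta|\le\delta\}$ decrease to this set as $\delta\to0$, and the grid becomes equidistributed as $N\to\infty$. This proves the claim.

Thus $\|e'\|_0=o(1)$ and $[e']\le C$, so $\|e'\|=o(1)$ by Lemma~\ref{l1}. Finally $L_0h=Lh-\lambda L_1h$, with $\lambda\|L_1h\|\le C\sqrt\lambda$. \endpf

Packet parts will be computed from an exact identity. If $\phi$ is supported in $U$, then $L^*E_\phi=\lambda j_\phi$, so that for every polynomial $G$
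\begin{equation}\label{dual}
\langle E_\phi,LG\rangle=\lambda\langle j_\phi,G\rangle\ .
\end{equation}

\noindent\emph{Proof of Theorem~\ref{t2}.} The idea is to write $Z$ as a time derivative plus a term on which the bath acts directly. Let $f$ be even, bounded and supported in $U$, and put
\[
y=\gamma v\ ,\qquad \xi_x=(1_Ur)_x^2\,(f\omega v)_x\ ,\qquad w=(A_0y)\cdot\xi-y\cdot A_0\xi\ .
\]
One has $A_0y=-\gamma\omega r$, $A_0^2y=-\omega^2y$ and $Sy=-\gamma y$. The field $\xi$ depends only on the modes in $U$. The terms $(A_0y)\cdot A_0\xi$ cancel in $L_0w$, and we are left with
\begin{equation}\label{w}
L_0w=y\cdot\Xi=-Su\ ,\qquad \Xi=-\omega^2\xi-A_0^2\xi+\gamma A_0\xi\ ,\qquad u=(1_Dv)\cdot\Xi\ ,
\end{equation}
because $\Xi$ also depends only on the modes in $U$. The polynomials $w$, $u$, $Su$ are admissible and of bounded size, so $\|w\|\le C$ and $\Dir(u)\le CN$.

We compute the packet part of $L_1w$. Since $L_0w$ is odd in $1_Dv$, it is orthogonal to $E_\phi$ for $\phi$ supported in $U$. So (\ref{dual}) gives $\langle E_\phi,L_1w\rangle=\langle j_\phi,w\rangle$. We let $\lambda\to0$ at fixed $N$ in this identity. The term $y\cdot A_0\xi$ does not contribute, by the same parity. In the other term, the two factors $v$ must be contracted with each other. The three remaining factors of $w$ must be contracted with $r^3$, since any other pairing equates, up to sign, a wave number in $D$ with one in $U$. Hence
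\[
\langle E_\phi,L_1w\rangle_0=-\frac1N\sum_U\phi f\omega^2m_N\ ,\qquad
m_N(k)=\frac6{N^2}\sum_{q+k_1+k_2=-k}\gamma(q)\omega(q)\,1_U(k_1)1_U(k_2)\ .
\]

The Riemann sums $m_N$ converge uniformly to a continuous function. This function is positive on the closure of $U$. Indeed, the sums $k_1+k_2$ fill the arc $|k_1+k_2|<2(\pi-\kappa)$. For $k\in[\kappa,\pi]$, the point $-k-q$ lies in this arc for all $q\in D$ close to $-\kappa$. For large $N$ we may therefore choose $f=1_U/(\omega^2m_N)$. Then $E_{1_U}+L_1w$ has zero packet part.

We apply Lemma~\ref{l3} to this polynomial, and use $L_1w=\lambda^{-1}(Lw+Su)$ and $\|Z-E_{1_U}\|\le C\lambda$. With $G=h-w/\lambda$, this gives
\begin{equation}\label{key}
Z=LG-\lambda^{-1}Su+e\ ,\qquad \|G\|\le C/\lambda\ ,\qquad\|e\|=o(1)\ .
\end{equation}
Put $b(s)=\langle Z,e^{sL}G\rangle$ and $n(s)=\langle Z,e^{sL}Su\rangle$. Then $\zeta=b'-n/\lambda+o(1)$ uniformly in $s$, with $|b|\le C/\lambda$ and $|\zeta|\le C$. By Lemma~\ref{l2}, $\int_0^\infty n^2\le C$. Since $SZ=0$, the same lemma and (\ref{AZ}) give $\int_0^\infty(\zeta')^2\le C\lambda^2$. Multiply by $\zeta$ and integrate by parts:
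\[
\int_0^t\zeta^2=\big[\zeta b\big]_0^t-\int_0^t\zeta'b-\frac1\lambda\int_0^t\zeta n+o(1)t
\le\frac C\lambda+C\sqrt t+\frac C\lambda\Big(\int_0^t\zeta^2\Big)^{1/2}+o(1)t\ .
\]
Since $\sqrt t\le\lambda^{-2}+\lambda^2t$, we conclude that $\int_0^t\zeta^2\le C\lambda^{-2}+o(1)t$. On the other hand, (\ref{split}) and $\zeta(0)=1-\theta+O(\lambda+1/N)$ give
\[
C_V-F(s)=\zeta(s)+O\big(\lambda+1/N+\min(1,1/s)\big)\ .
\]
This proves the first assertion.

The bound on $\zeta'$ shows that $\tau\mapsto\zeta(\tau/\lambda^2)$ is uniformly H\"older continuous. So convergent subsequences exist, by the Arzel\`a--Ascoli theorem. Each limit of $\zeta(\tau/\lambda^2)$ equals $1-\theta$ at $\tau=0$. It is also uniformly continuous and square integrable on $(0,\infty)$, so it vanishes at infinity. \endpf

\noindent\emph{Proof of Theorem~\ref{t3}.} Let $f$ be even and smooth, with compact support in $U$. We first solve $L_0g=j_f$ with $[g]\le C_f$.

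One has $j_f={:}j_f{:}+3(f\omega v)\cdot r$, and the last term equals $L_0(\frac32r\cdot fr)$. For $k\in U$, one has $\hat r_k=\sum_\sigma a^\sigma_k$ and $\omega\hat v_k=\sum_\sigma i\sigma\omega a_k^\sigma$. After symmetrization, the kernel of ${:}j_f{:}$ on a block is therefore $i\Delta_f/4$, where
\[
\Delta_f=\sum_{k_j\in U}\sigma_jf(k_j)\omega(k_j)\ ,
\]
and all factors in $D$ are equal to $\hat r$. By (\ref{res}), it suffices to show that
\begin{equation}\label{small}
|\Delta_f|\le C_f\,(|\Delta|+W)\ .
\end{equation}

Since $\kappa\ge\pi/2$, we have $\sqrt2<\omega\le2$ on $U$. Hence $|\Delta|\ge2\sqrt2-2$, unless the factors in $U$ carry as many plus signs as minus signs. Three cases remain.

(i) No factor is in $U$. Then $\Delta_f=0$.

(ii) Two factors are in $U$, with wave numbers $k_1,k_2$ and opposite signs. The distance of $k_2$ from $-k_1$ is at most $CW$, and $f\omega$ is even and Lipschitz. So $|\Delta_f|\le C_fW$.

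(iii) All four factors are in $U$, with signs $(+,+,-,-)$. Write $k_j=\pi+s_j$, with $|s_j|<\pi/2$. Then $\sum s_j$ is a multiple of $2\pi$ of modulus less than $2\pi$, so it vanishes. For any even function $\chi$ of class $C^2$,
\[
\chi(s_1)+\chi(s_2)-\chi(s_3)-\chi(s_4)=(s_1+s_3)(s_1+s_4)\int_0^1\!\!\int_0^1\chi''\big(s_1-\alpha(s_1+s_3)-\alpha'(s_1+s_4)\big)\,d\alpha\,d\alpha'\ .
\]
The argument of $\chi''$ is a convex combination of $s_1,s_2,-s_3,-s_4$. We apply the formula to $f\omega$ and to $\omega$, as functions of $s$. Since $\omega''=-\omega/4\le-\sqrt2/4$, we get $|\Delta_f|\le C_f|\Delta|$.

This proves (\ref{small}). Setting $g=0$ on the blocks with $|\Delta|+W=0$, we have found $g$, and
\begin{equation}\label{corr}
L(E_f+\lambda g)=\lambda^2L_1g\ .
\end{equation}

Next we compute the packet part of $L_1g$. Take $G=E_f+\lambda g$ in (\ref{dual}). Since $\langle j_\phi,E_f\rangle=0$ by parity in $v$, we get $\langle E_\phi,L_1g\rangle=\langle j_\phi,g\rangle$, and by continuity this also holds at $\lambda=0$. The quadratic part of $g$ is even under $\Theta$. So is the part coming from the blocks with $W=0$, whose kernel $\Delta_f/4\Delta$ is unchanged when all signs are reversed. These parts are orthogonal to $j_\phi$. On the other blocks, $g=-\int_0^\infty e^{sL_0}{:}j_f{:}\,ds$.

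Put $c_k(s)=(e^{sM_k})_{11}$, and let an index $j$ denote evaluation at $k_j$. The factor $v$ of $j_\phi$ is contracted either with the factor $v$ of $j_f$, in $6$ ways, or with a factor $r$, in $18$ ways. Hence the packet part of $L_1g$ is $-\Lambda_Nf$, where
\begin{equation}\label{LamN}
(\Lambda_Nf)(k_1)=\frac{6\omega_1}{N^2}\sum_{\substack{k_2+k_3+k_4=-k_1\\W>0}}\int_0^\infty\Big[f_1\omega_1\cos(\omega_1s)\,c_2(s)-3f_2\omega_2\sin(\omega_1s)\sin(\omega_2s)\Big]c_3(s)c_4(s)\,ds\ .
\end{equation}

Each time integral here is a finite combination of entries of matrices $\mathcal M^{-1}$. By (\ref{res}) it is bounded by a constant, except when exactly two wave numbers $q,q'$ lie in $D$. In that case it is bounded by $C/(|q|+|q'|)$, and the region $|q|+|q'|<\delta$ contributes at most $C\delta$, uniformly in $N$ and $k_1$. Elsewhere the summand is piecewise continuous, with jumps only where some $k_j=\pm\kappa$.

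It follows that, for $f$ continuous on the closure of $U$, $\Lambda_Nf$ converges uniformly to a continuous function $\Lambda f$. This function is given by (\ref{LamN}) with the sum replaced by an integral. So $\Lambda$ is the sum of a bounded multiplication operator and an integral operator whose symmetric kernel has uniformly integrable rows. By Schur's test it is bounded on $L^2(U)$.

The function $c_k$ solves $c''+\gamma c'+\omega^2c=0$ with $c(0)=1$ and $c'(0)=0$, so $c_k(s)=\int e^{i\nu s}\rho_k(d\nu)$. Insert this in (\ref{LamN}), integrate against $f_1$ and symmetrize. The result is (\ref{Lam}).

For the lower bound, keep in (\ref{Lam}) only the terms with three wave numbers in $D$. They give
\[
(f,\Lambda f)\ge6\pi\int_{k_1\in U;\ k_2,k_3,k_4\in D}\frac{dk_1dk_2dk_3}{(2\pi)^3}\ f_1^2\,\omega_1^2\,(\rho_{k_2}*\rho_{k_3}*\rho_{k_4})(\omega_1)\ .
\]
Represent $k_1$ in $[-\pi,\pi]$ and restrict $k_2,k_3,k_4$ to a fixed small neighbourhood of $-k_1/3$. Since $\pi/6\le|k_1|/3\le\pi/3$, these wave numbers stay in a compact subset of $D\setminus\{0\}$. There the triple convolution is continuous and positive. Hence $\Lambda\ge c$.

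We now pass to the limit. Apply Lemma~\ref{l3} to $L_1g$, and put $\Psi(f)=E_f+\lambda g-\lambda^2h$. By (\ref{corr}),
\begin{equation}\label{test}
\|\Psi(f)-E_f\|=o(1)\ ,\qquad\|\lambda^{-2}L\Psi(f)+E_{\Lambda f}\|=o(1)\ .
\end{equation}

Fix $\tau_0,\delta>0$, and let $f_\tau=e^{-\tau\Lambda}1$. Choose an orthonormal basis of the even functions in $L^2(U)$ consisting of smooth functions of compact support. Let $\phi_\tau$ be the projection of $f_\tau$ on the first $m$ of them. Since $\Lambda$ is bounded, we can fix $m$ so large that
\[
\|\phi_\tau-f_\tau\|_{L^2}+\|\partial_\tau\phi_\tau+\Lambda\phi_\tau\|_{L^2}\le\delta\qquad(0\le\tau\le\tau_0)\ .
\]
Extend $\Psi$ linearly from these $m$ functions. By Lemma~\ref{l1}, $\|E_\chi\|\to\|\chi\|_{L^2}$ for every $\chi$ continuous on the closure of $U$, and only a finite-dimensional family of such $\chi$ occurs here. So (\ref{test}) gives
\[
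\|Z-\Psi(\phi_0)\|\le\delta+o(1)\ ,\qquad\|(\partial_\tau-\lambda^{-2}L)\Psi(\phi_\tau)\|\le\delta+o(1)\ .
\]
By Duhamel's formula, uniformly in $\tau\le\tau_0$,
\[
\|e^{\tau L/\lambda^2}Z-E_{\phi_\tau}\|\le(1+\tau_0)\delta+o(1)\ .
\]
Since $\delta$ is arbitrary, $\zeta(\tau/\lambda^2)\to(1,f_\tau)$ uniformly on $[0,\tau_0]$. The same estimate gives $\|e^{\tau_0L/\lambda^2}Z\|\le e^{-c\tau_0}+o(1)$, and by contractivity this bound persists at all later times. Since $\tau_0$ is arbitrary, the convergence is uniform on $[0,\infty)$. Together with (\ref{split}), this proves the theorem. \endpf

For a band bath, the two time scales suggested by the simulations of \cite{CG} are thus both present for Gibbs-distributed data, however long the chain is. The height of the plateau is the fraction of modes that the bath reaches directly. Its lifetime is set by the anharmonicity, which eventually carries the energy of all the other modes to the bath. No sharp critical temperature is involved: a measurement of given duration $t\gg1$ returns $\theta$ when $\lambda\ll t^{-1/2}$, and returns the canonical value on average when $t^{-1/2}\ll\lambda\ll1$. With the Landau--Teller profile the specific heat even tends to zero with $T$, for all times $t\ll\lambda^{-2}\ell^{-3}$, in agreement with the numerical indications of \cite{CG99}.

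Two questions remain open. The first is the exact curve for $\kappa<\pi/2$. In that range the undamped modes have umklapp resonances among themselves, so that (\ref{small}) fails and we have only Theorems~\ref{t1} and~\ref{t2}. The second is the collision model of \cite{CG} itself. Our theorems do not cover it, and in particular they do not determine the value $0.75$ observed there.

\begin{thebibliography}{99}
\bibitem{FPU} E. Fermi, J. Pasta and S. Ulam, Los Alamos Report LA-1940 (1955).
\bibitem{BGG} L. Berchialla, L. Galgani and A. Giorgilli, \emph{Localization of energy in FPU chains}, Discrete Contin. Dyn. Syst. \textbf{11}, 855 (2004).
\bibitem{survey} D. Bambusi, A. Carati and A. Maiocchi, \emph{A survey on rigorous results for the dynamics of periodic FPU chains}, arXiv:2606.07018.
\bibitem{MBC} A. Maiocchi, D. Bambusi and A. Carati, \emph{An averaging theorem for FPU in the thermodynamic limit}, arXiv:1307.7017.
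\bibitem{GMMP} T. Grava, A. Maspero, G. Mazzuca and A. Ponno, \emph{Adiabatic invariants for the FPUT and Toda chain in the thermodynamic limit}, arXiv:2001.08070.
\bibitem{Mai} A. M. Maiocchi, \emph{Freezing of the optical-branch energy in a diatomic FPU chain}, arXiv:1808.09359.
\bibitem{LS} J. Lukkarinen and H. Spohn, \emph{Anomalous energy transport in the FPU-$\beta$ chain}, Comm. Pure Appl. Math. \textbf{61}, 1753 (2008).
\bibitem{VW} K. Vassilev and B. Wu, \emph{Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system}, arXiv:2605.19308.
\bibitem{CG} A. Carati and L. Galgani, \emph{Metastable states in the FPU system}, arXiv:cond-mat/0502174; see also Europhys. Lett. \textbf{75}, 528 (2006).
\bibitem{CG99} A. Carati and L. Galgani, \emph{On the specific heat of Fermi--Pasta--Ulam systems and their glassy behavior}, J. Stat. Phys. \textbf{94}, 859 (1999).
\bibitem{DK} A. Dymov and S. Kuksin, \emph{Formal expansions in stochastic model for wave turbulence 1: kinetic limit}, arXiv:1907.04531.
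\bibitem{GH} R. Grande and Z. Hani, \emph{Rigorous derivation of damped-driven wave turbulence theory}, arXiv:2407.10711.
\bibitem{LT} L. Landau and E. Teller, Phys. Z. Sowjetunion \textbf{10}, 34 (1936).
\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes} (Springer, 2012), Chapter 2.
\bibitem{BH} C. Bernardin and F. Huveneers, \emph{Small perturbation of a disordered harmonic chain by a noise and an anharmonic potential}, arXiv:1111.6383.
\bibitem{Vil} C. Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. \textbf{202}, no. 950 (2009).
\bibitem{Kur} T. G. Kurtz, \emph{A limit theorem for perturbed operator semigroups with applications to random evolutions}, J. Funct. Anal. \textbf{12}, 55 (1973).
\end{thebibliography}

\end{document}
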